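\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem*{introtheorem}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{constr}[thm]{Construction}
\newtheorem{notat}[thm]{Notation}
\newtheorem{setup}[thm]{Setup}
\newtheorem{sit}[thm]{Situation}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Mb}{\overline{M}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\End}{End}

\title{Galois Groups of Rational Curve Counts in Projective Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

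\begin{document}

\begin{abstract}
Given general linear subspaces of $\PP^n$ which are met by finitely many rational curves of degree $d$, we determine how monodromy permutes these curves. The group is the full symmetric group, whatever $n$, $d$ and the dimensions of the subspaces may be. For $d=1$ this completes a theorem of Brooks, Mart\'in del Campo and Sottile on Schubert problems of lines. The same conclusion holds for general translates of smooth subvarieties, apart from one explicit kind of exception in the range $2\le d\le n$. The proof recovers a curve at which two solutions collide from a leaf of a foliation attached to the branch divisor.
\end{abstract}

\maketitle

\section{Introduction}

All varieties are defined over $\CC$. We consider the following enumerative problem.

\begin{setup}\label{setup}
Let $\PP^n$ be the space of lines in a vector space $V$, with $n\ge 2$, and let $d\ge 1$. Let $Z_1,\ldots,Z_m\subset\PP^n$ be smooth, irreducible, closed subvarieties of dimensions $k_i\le n-2$. We assume:
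\begin{itemize}
\item (Hypothesis A) $\sum_i (n-1-k_i)=(n+1)d+n-3$.
\item (Hypothesis B) If $d\ge 2$ and $J$ is a set of $d+2$ indices with $\sum_{j\in J}k_j=n-d$, then $Z_j$ is linear for every $j\in J$.
\end{itemize}
\end{setup}

By Hypothesis A, a finite number $N$ of rational curves of degree $d$ meet general translates of all the $Z_i$. Our aim is to find which permutations of these curves are produced by moving the translates.

\begin{rmk}
Hypothesis B holds if all the $Z_i$ are linear, if $d=1$, or if $d>n$. It cannot be omitted; see Remark~\ref{rmk_B}. When the $Z_i$ are linear, the numbers $N$ are the genus zero Gromov--Witten invariants of $\PP^n$.
\end{rmk}

\begin{defn}
Let $\Mb=\Mb_{0,m}(\PP^n,d)$ be the coarse space of stable maps, let $Y=SL(V)^m$, and let
$$
I=\{(u,g_1,\ldots,g_m)\in\Mb\times Y : ev_i(u)\in g_iZ_i \text{ for all } i\}.
$$
The \textit{Galois group} $\GG\subseteq S_N$ of the problem is the monodromy group of the projection $\pi:I\to Y$.
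\end{defn}

The modern study of such groups starts with Harris \cite{Harris}; see \cite{SY} for a survey. A group smaller than $S_N$ reveals a hidden structure on the set of solutions. This happens for the lines on a cubic surface, and also for some Schubert problems in Grassmannians \cite{Vakil}. In degree one, the best general result known to us is the following. Its proof uses the degeneration method of Vakil \cite{Vakil}; see also \cite{SW}.

\begin{thm}(\cite{BMS})\label{thm_BMS}
The Galois group of every Schubert problem of lines in $\PP^n$ contains the alternating group.
\end{thm}

This leaves two possibilities for each problem of lines, and we know of no comparable result valid in all degrees. If one of the $Z_i$ is a linear space of positive dimension, one can try to apply the uniform position theorem to the variety swept out by the curves meeting the others. This requires those curves to form an irreducible family which covers that variety only once. If all the $Z_i$ are points, the method gives nothing. Our result treats all cases together.

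\begin{introtheorem} (See Theorem~\ref{thm_main})
In Setup~\ref{setup}, the Galois group $\GG$ is the full symmetric group $S_N$.
\end{introtheorem}

Since $Y$ is simply connected and $I$ is irreducible, it is enough to show that the monodromy around each component $B$ of the branch divisor is a transposition. The main difficulty is to exclude several collisions of solutions over the same point of $B$. The conormal line of $B$ determines a tuple of flags, each consisting of a point and a hyperplane. In Section~\ref{sec_foliation} we foliate the variety of these tuples by letting one flag move while the others stay fixed. We show that along a leaf the moving point traces out the curve at which the collision occurs, so that this curve is unique (Theorem~\ref{thm_foliation}). In Section~\ref{sec_geometry} we take reducible curves apart and glue them again, to show that they cause no branching. Section~\ref{sec_application} states the consequences for linear conditions.

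Several ingredients have predecessors. Deducing uniqueness from a conormal vector is familiar from projective duality, and from the work of Chiantini and Ciliberto on secant varieties \cite{CC}. The description of normal bundles by relations among partial derivatives is used by Sacchiero \cite{Sacchiero} and by Coskun and Riedl \cite{CR}, and we follow \cite{CR} in counting curves by first fixing the relation. For point conditions on convex threefolds, the local structure of the critical points was studied by Welschinger \cite{Wel}.

\begin{notat}
We write $\hat p\in V$ for a nonzero vector above $p\in\PP^n$, and a dot for the pairing of $V^*$ with $V$. If $f(s,t)$ is a binary form with coefficients in $V$ or $V^*$, then $f_s,f_t$ are its partial derivatives, $f(t)$ means $f(1,t)$, and $f'$ is the derivative of $f(t)$. A \textit{summand} of a bundle $\bigoplus\OO(a_i)$ on $\PP^1$ is one of the integers $a_i$. We write $\CC[\eps]$ for the dual numbers. For the basic properties of $\Mb$ and its boundary we refer to \cite{FP}. There is nothing to prove if $N\le 1$, so \textit{we assume that $N\ge 2$}.
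\end{notat}

\section{Preliminaries}\label{sec_prelim}

The map $I\to\Mb$ is a fiber bundle with smooth irreducible fibers. Hence $I$ is normal and irreducible, and $\dim I=\dim Y$ by Hypothesis A. The map $\pi$ is proper. Hypothesis A gives $m\ge 3$, except for the problem of a line through two points, where $N=1$. So stable maps with smooth domain have no nontrivial automorphisms. The same is true of the general point of each boundary divisor.

The stabilizer of a point $p$ in $SL(V)$ acts transitively on $\PP^n\setminus\{p\}$ and on the tangent directions at $p$. As $k_i\le n-2$, we obtain:
\begin{equation}\label{eq_once}
\begin{minipage}{0.85\textwidth}
if $p$ is a smooth point of a curve $C$, then a general translate of $Z_i$ through $p$ meets $C$ only at $p$ and is not tangent to $C$.
\end{minipage}
\end{equation}
In particular the points of a general fiber of $\pi$ correspond bijectively to the $N$ curves being counted.

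\begin{defn}
A prime divisor $R\subset I$ is \textit{branching} if $\pi(R)$ is a divisor and $d\pi$ is not invertible at the general point of $R$.
\end{defn}

At a general point of a branching divisor there are analytic coordinates in which $R=\{z_1=0\}$ and
\begin{equation}\label{eq_local}
\pi(z_1,z_2,\ldots)=(z_1^r,z_2,\ldots),\qquad r\ge 2.
\end{equation}
We call $r$ the \textit{index} of $R$.

\begin{lem}\label{lem_monodromy}
Suppose that each branching divisor $R$ has index $2$, and that the fiber of $\pi$ over a general point of $\pi(R)$ contains only one point lying on a branching divisor. Then $\GG=S_N$.
\end{lem}

\begin{proof}
The map $\pi$ is finite outside a subset of $Y$ of codimension at least two. Because $Y$ is simply connected, $\GG$ is generated by the conjugates of small loops around the divisors $\pi(R)$. By assumption these act as transpositions. The group $\GG$ is transitive because $I$ is irreducible, and a transitive group generated by transpositions is $S_N$.
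\end{proof}

Let $x=(u,g_1,\ldots,g_m)\in I$, where $u$ has no nontrivial automorphisms. Put $p_i=ev_i(u)$, and let $T_i\subset V$ be the cone over the embedded tangent space of $g_iZ_i$ at $p_i$. Right translation and the trace form identify both the tangent and the cotangent spaces of $Y$ with $\mathfrak{sl}(V)^m$. A covector at $\pi(x)$ will be called \textit{critical at $x$} if it vanishes on the image of $d\pi_x$.

\begin{lem}\label{lem_covector}
Let $T\subseteq T_u\Mb$ be a subspace. A covector $A$ vanishes on the images of all vectors of $T_xI$ lying over $T$ if and only if $A=(\hat p_i\otimes\alpha_i)_i$, where $\alpha_i\in V^*$ vanishes on $T_i$ and
$$
\sum_i\alpha_i\cdot\delta\hat p_i=0\qquad\text{for every variation }\delta\in T.
$$
For $T=T_u\Mb$ the same description holds at points with values in $\CC[\eps]$.
\end{lem}

\begin{proof}
The vectors in question form the kernel of the map
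$$
T\oplus\mathfrak{sl}(V)^m\longrightarrow\bigoplus_i V/T_i,\qquad(\delta,\xi_1,\ldots,\xi_m)\mapsto(\xi_i\hat p_i-\delta\hat p_i)_i.
$$
A linear form vanishes on the kernel exactly when it is the pullback of a form $(\alpha_i)$ on the target. The displayed condition says that this pullback is zero on $T$. For $T=T_u\Mb$ the map is a surjection of vector bundles near $x$, which gives the last statement.
\end{proof}

Let $U_d$ be the space of $V$-valued binary forms of degree $d$ without base points. It has dimension $(n+1)(d+1)$. To $f\in U_d$ we attach two globally generated bundles on $\PP^1$. The first is
$$
E_f=(V\otimes\OO)/\OO(-d)=f^*T_{\PP^n}\otimes\OO(-d),
$$
of rank $n$ and degree $d$. The second, $Q_f$, is the quotient of $V\otimes\OO$ by the saturation of the image of $(f_s,f_t):\OO(1-d)^2\to V\otimes\OO$. It has rank $n-1$ and degree $2d-2-b$, where $b$ is the degree of the ramification divisor of $f$. The twist $Q_f(d)$ is the normal sheaf of $f$ modulo torsion. We use the same notation for $V^*$-valued forms.

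\begin{defn}
A form $f\in U_d$ is \textit{good} if it defines an immersion and $h^1(\End E_f)\le 1$.
\end{defn}

\begin{lem}\label{lem_good}
If $n\ge 3$, the forms which are not good have codimension at least two in $U_d$. If $f$ is good, the largest summand of $E_f$ is at most $d/n+1$, and it exceeds the second smallest by at most one.
\end{lem}

\begin{proof}
Ramification at a given point is a condition of codimension at least $n$, so the non-immersions have codimension at least $n-1$. Up to scalars, the forms with $E_f\cong E$ correspond to surjections $V\otimes\OO\to E$ modulo automorphisms of $E$. These depend on
$$
(n+1)(d+n)-h^0(\End E)=(n+1)(d+1)-1-h^1(\End E)
$$
parameters, which proves the first statement. If $h^1(\End E)\le 1$, then either the summands of $E$ differ by at most one, or they are $c-1,c,\ldots,c,c+1$ for some $c$.
\end{proof}

We will use two results from the literature.

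\begin{thm}(\cite{Sacchiero}; see also \cite{Ran})\label{thm_sacchiero}
For $d\ge \rho\ge 2$, the summands of the normal bundle of a general map $\PP^1\to\PP^\rho$ of degree $d$ differ by at most one.
\end{thm}

\begin{thm}(\cite{EH}, Theorem 2.3)\label{thm_EH}
Prescribe ramification sequences of total weight $w$ at given distinct points of $\PP^1$. The linear series of degree $e$ and dimension $\rho$ having at least this ramification have codimension at least $w$ in the Grassmannian of all such series.
\end{thm}

\section{The Foliation}\label{sec_foliation}

A point of $I$ with smooth domain is represented by data $(f,t_i,g_i)$, where $f\in U_d$, the $t_i\in\CC$ are distinct, and $[f(t_i)]\in g_iZ_i$. We take $\hat p_i=f(t_i)$.

For $e\ge 0$, let $\LL_e$ be the scheme of pairs $(f,\psi)$, where $f\in U_d$ and $\psi$ is a nonzero $V^*$-valued form of degree $e$ with
\begin{equation}\label{eq_relation}
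\psi\cdot f_s=\psi\cdot f_t=0.
\end{equation}
These equations say that $\psi\in H^0(Q_f^*(e))$. By Euler's formula they are equivalent to $\psi\cdot f=\psi\cdot f'=0$ and, if $e\ge 1$, to $\psi_s\cdot f=\psi_t\cdot f=0$. They amount to $2(d+e)$ scalar equations, so every component of $\LL_e$ has dimension at least
$$
\lambda_e=(n+1)(d+e+2)-2(d+e).
$$

\begin{lem}\label{lem_relation}
Let $J\subseteq\{1,\ldots,m\}$ and $e=|J|-d-2$. The formula
$$
\sum_{j\in J}\frac{\alpha_j}{t-t_j}=\frac{\psi(t)}{\prod_{j\in J}(t-t_j)}
$$
gives a bijection between the critical covectors at $(f,t_i,g_i)$ with $\alpha_i=0$ for $i\notin J$, and the solutions $\psi$ of \eqref{eq_relation} of degree $e$ such that $\psi(t_j)$ vanishes on $T_j$ for all $j\in J$. (For $e<0$ the only solution is zero.) The same is true over $\CC[\eps]$.
\end{lem}

\begin{proof}
Apply Lemma~\ref{lem_covector}. Variations of $f$ give the conditions $\sum\alpha_jt_j^k=0$ for $0\le k\le d$. They say that the left side is $O(t^{-d-2})$ at infinity, that is, $\deg\psi(t)\le e$. Variations of the $t_j$ give $\alpha_j\cdot f'(t_j)=0$, and $\alpha_j\cdot f(t_j)=0$ because $f(t_j)\in T_j$. The polynomials $\psi\cdot f$ and $\psi\cdot f'$ have degree at most $|J|-2$, so they vanish at all the $t_j$ if and only if they are zero.
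\end{proof}

\begin{sit}\label{sit}
For the rest of this section, $R$ is a branching divisor which does not lie over the boundary of $\Mb$, and $B=\pi(R)$. By \eqref{eq_local}, the critical covectors at a general point of $R$ form a line, namely the conormal line of $B$. Let $J$ be the set of indices at which a generator of this line is nonzero. It depends only on $B$. Put $e=|J|-d-2$, so that $e\ge 0$.
\end{sit}

\begin{constr}\label{constr}
For an irreducible component $\KK$ of $\LL_e$, taken with its reduced structure, let $\tilde\KK$ be the space of data $(f,\psi,t_i,g_i)$ such that $(f,\psi)\in\KK$, the data $(f,t_i,g_i)$ represent a point of $I$, and $\psi(t_j)$ is nonzero and vanishes on $T_j$ for $j\in J$. The conditions on $g_j$ say that $g_j^{-1}$ takes the flag $([f(t_j)],[\psi(t_j)])$ into the conormal variety of $Z_j$. This variety is irreducible, and $SL(V)$ acts transitively on flags with connected stabilizers. So $\tilde\KK$ is irreducible.

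By Lemma~\ref{lem_relation}, the images of the finitely many $\tilde\KK$ cover a dense subset of $R$. They lie in the locus where $d\pi$ is not invertible, which is not dense in $I$. Hence one of them has closure exactly $R$. We fix such a $\KK$. A general point of $R$ then comes from a general pair $(f,\psi)\in\KK$, general points $t_i$, and elements $g_i$ which are general subject to the stated conditions.
\end{constr}

\begin{lem}\label{lem_general}
Let $(f,\psi)$ be a general point of $\KK$.
\begin{enumerate}[(i)]
\item The image of $\KK$ in $U_d$ has codimension at most one.
\item The form $\psi$ has no base point.
\item If $d\ge 2$, then $e\ge 1$.
\item If $n\ge 3$, then $f$ is good. If $n=2$, then $Q_f\cong\OO(e)$ and $f$ has a single ramification point, at which $f,f'',f'''$ are independent. In both cases $f$ is birational onto its image.
\end{enumerate}
\end{lem}

\begin{proof}
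Part (i) holds because $R$ is a divisor. If $\psi=l\psi_1$ with $l$ a linear form, then $l_1\psi_1$ gives a critical covector for every linear form $l_1$. The critical covectors form a line, so (ii) follows.

Suppose that $e=0$. The scheme $\LL_0$ is irreducible of dimension $(n+1)+n(d+1)$, and the vanishing of $\psi$ on $T_j$ imposes $k_j$ conditions on $g_j$. Since $\psi$ is determined up to a scalar by a general point of $R$, we find that $R$ has codimension $d+1-n+\sum_Jk_j$. Thus $\sum_Jk_j=n-d$. If $d\ge 2$, Hypothesis B shows that the $Z_j$ with $j\in J$ are linear, so that the $g_jZ_j$ all lie in the hyperplane $\psi=0$. To lie in a common hyperplane is a condition of codimension at least $\sum_J(k_j+1)-n=2$ on $Y$. As $B$ is a divisor, this proves (iii).

For $n\ge 3$, part (iv) follows from (i) and Lemma~\ref{lem_good}. For $n=2$ we have $m=3d-1$, so $e\le 2d-3$, and $d\ge 3$ because $N\ge 2$. By (ii) the line bundle $Q_f$ is $\OO(e)$, so $f$ is ramified. The ramified forms make up an irreducible hypersurface in $U_d$. In a suitable coordinate its general member is a general projection of $(1,t^2,t^3,\ldots,t^d)$, which has the stated properties. Finally, a map which is not birational onto its image has at least two ramification points.
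\end{proof}

We will show that $f$ cannot move if $|J|-1$ of its flags are held fixed. This is easy when no summand of $Q_f$ exceeds $e$. Otherwise we will exchange the roles of $f$ and $\psi$, using the next three lemmas. In these we assume $n\ge 3$ and put
$$
a=\left\lceil\frac{2d-2}{n-1}\right\rceil .
$$
For $1\le c\le a$, let $\LL_c^\circ\subset\LL_c$ be the open set where $f$ is good and $\psi$ has no base point.

\begin{lem}\label{lem_summands}
If $(f,\psi)\in\LL_c^\circ$, then no summand of $Q_\psi$ exceeds $d$.
\end{lem}

\begin{proof}
The form $f$ is a section of $Q_\psi^*(d)$. Suppose that $Q_\psi=\OO(b_1)\oplus Q'$ with $b_1\ge d+1$. Then $f$ lies in the subbundle $Q'^*(d)$, so $(V\otimes\OO)/Q'^*$ is a quotient bundle of $E_f$ of rank $3$. Its degree is
$$
\deg Q'\le(2c-2)-(d+1)\le 2a-d-3.
$$
If $n\ge 5$, then $2a\le d$ and this degree is negative, which is impossible. If $n=4$, then $3a\le 2d$, so $E_f$ has a line subbundle of degree at least $2d/3+3$, contrary to Lemma~\ref{lem_good}. If $n=3$, the quotient is $E_f$ itself and $a=d-1$, which gives $d\le d-5$.
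\end{proof}

\begin{lem}\label{lem_dimension}
Every component of $\LL_c^\circ$ has dimension $\lambda_c$, and at its general point $\psi$ is an immersion.
\end{lem}

\begin{proof}
Consider the stratum of forms $\psi$ whose image spans a $\PP^\rho$ and whose ramification divisor has degree $b$. By Lemma~\ref{lem_summands}, a nonempty fiber of $\LL_c^\circ$ over such a $\psi$ has dimension
$$
h^0(Q_\psi^*(d))=(n-1)(d+1)-(2c-2-b).
$$
If the stratum has codimension $\kappa$ among all forms of degree $c$, the part of $\LL_c^\circ$ above it therefore has dimension at most $\lambda_c+b-\kappa$. It suffices to show that $\kappa>b$ whenever $b>0$ and this part is nonempty.

A point at which $\psi$ ramifies to order $\nu$ has weight at least $\rho\nu$ for the linear series spanned by the coordinates of $\psi$. There are at most $b$ such points. Letting them move and applying Theorem~\ref{thm_EH}, we see that these series have codimension at least $(\rho-1)b$ in their Grassmannian. Hence
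$$
\kappa\ge(n-\rho)(c-\rho)+(\rho-1)b.
$$
If $b>0$ then $c>\rho$, so $\kappa>b$ when $\rho\ge 2$. If $\rho=1$, then $b=2c-2$, and $\kappa>b$ unless $n=3$. In that last case the immersion $f$ takes values in a line. Then $d=1$ and $a=0$, which is excluded by $1\le c\le a$.
\end{proof}

\begin{lem}\label{lem_range}
Let $(f,\psi)\in\KK$ be general. If some summand of $Q_f$ exceeds $e$, then $1\le e\le a$.
\end{lem}

\begin{proof}
For $d=1$ the bundle $Q_f$ is trivial. So $d\ge 2$, and $e\ge 1$ by Lemma~\ref{lem_general}. The forms whose coefficient matrix does not have maximal rank have codimension $|n-d|+1$. By Lemma~\ref{lem_general}(i), one of the following three cases occurs.

If $d<n$, then $f$ is a rational normal curve in its span, and $Q_f=\OO^{n-d}\oplus\OO(2)^{d-1}$. Hence $e=1\le a$.

If $d=n$ and $f$ is a general map to a hyperplane, then $a=2$, and we apply Theorem~\ref{thm_sacchiero}. For $n\ge 4$ the largest summand of $Q_f$ is $3$, so $e\le 2$. For $n=3$ we have $Q_f=\OO\oplus\OO(4)$, which has no quotient $\OO(e)$ with $1\le e\le 3$, contrary to Lemma~\ref{lem_general}(ii).

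In the remaining case $f$ spans $\PP^n$, so all summands of $Q_f$ are positive. Suppose that $e>a$. Then some summand is at least $a+2$. The average of the summands is at most $a$, so the smallest one, $c$, satisfies $1\le c\le a-1$. It follows that $h^1(Q_f^*(c))\ge 2$, and that the nonzero sections of $Q_f^*(c)$ vanish nowhere. As $f$ varies, these sections form a subvariety of $\LL_c^\circ$ of dimension at least
$$
(n+1)(d+1)-1+\chi(Q_f^*(c))+2=\lambda_c+1.
$$
This contradicts Lemma~\ref{lem_dimension}.
\end{proof}

We now allow $n=2$ again.

\begin{prop}\label{prop_rigid}
Let $(f,\psi)\in\KK$ be general, and let $(f_\eps,\psi_\eps)$ be a $\CC[\eps]$-point of $\LL_e$ extending it. Suppose that there are $d+e+1$ elements $t_{j,\eps}\in\CC[\eps]$, distinct modulo $\eps$, such that the points $[f_\eps(t_{j,\eps})]$ and $[\psi_\eps(t_{j,\eps})]$ are independent of $\eps$. Then $f_\eps$ is obtained from $f$ by rescaling and reparametrization.
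\end{prop}

\begin{proof}
Let $v\in H^0(f^*T_{\PP^n})$ be the variation of $f$. We must show that it comes from $H^0(T_{\PP^1})$. Its image in $H^0(Q_f(d))$ vanishes at $d+e+1$ points. If no summand of $Q_f$ exceeds $e$, this image is zero, and we are done when $f$ is an immersion.

For $n=2$ the same argument shows that $v$ comes from a vector field with at most a simple pole at the ramification point. Put this point at $t=0$, and choose coordinates in which locally $f=(1,\,t^2+\cdots,\,t^3+\cdots)$. Then $f'(0)=0$, and $\psi(0)$ is a nonzero multiple of $(0,0,1)$. Write $v=(\mu/t+w(t))f'$ with $\mu\in\CC$ and $w$ regular. At $t=0$ the equation $\psi_\eps\cdot f_\eps'=0$ gives $\psi(0)\cdot v'(0)=0$. The last coordinate of $v'(0)$ is $3\mu$, so $\mu=0$.

It remains to treat the case where $n\ge 3$ and some summand of $Q_f$ exceeds $e$. By Lemmas~\ref{lem_summands}--\ref{lem_range}, $\psi$ is an immersion and no summand of $Q_\psi$ exceeds $d$. The first paragraph now applies to $\psi$. After rescaling and a common reparametrization we may therefore assume that $\psi_\eps=\psi$. As $\psi$ is an immersion, the $t_{j,\eps}$ are then constant. So $v$, as a section of $E_f(d)$, vanishes at $d+e+1$ points.

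The forms $\psi_s$ and $\psi_t$ are generically independent sections of $E_f^*(e-1)$. Hence at least two summands of $E_f$ are at most $e-1$. By Lemma~\ref{lem_good} no summand of $E_f$ exceeds $e$, and so $v=0$.
\end{proof}

\begin{cor}\label{cor_index}
The divisor $R$ has index $2$.
\end{cor}

\begin{proof}
Suppose that $r\ge 3$ in \eqref{eq_local}. At a general point of $R$, consider the nonzero tangent vector given by $z_1=\eps$, with the other coordinates constant. Represent it by data $(f_\eps,t_{i,\eps},g_i)$. Its image in $Y$ is constant. The differential $A$ of the first coordinate on $Y$ pulls back to $r\eps^{r-1}dz_1=0$, so the constant covector $A$ is critical over $\CC[\eps]$.

Write $A=(f_\eps(t_{i,\eps})\otimes\alpha_{i,\eps})_i$ as in Lemma~\ref{lem_covector}. Since $A$ is constant, $\alpha_{i,\eps}=0$ for $i\notin J$, while $[f_\eps(t_{j,\eps})]$ and $[\alpha_{j,\eps}]$ are constant for $j\in J$. By Lemma~\ref{lem_relation} and Proposition~\ref{prop_rigid}, we may assume that $f_\eps=f$. Then $t_{j,\eps}$ is constant for $j\in J$, because $f$ is unramified at $t_j$. For $i\notin J$, the point $t_{i,\eps}$ is constant by \eqref{eq_once}. So the tangent vector is zero, a contradiction.
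\end{proof}

We can now define the foliation. The conormal line of $B$, spanned by $(\hat p_i\otimes\alpha_i)_i$, gives a rational map
$$
\gamma:B\dashrightarrow(\PP(V)\times\PP(V^*))^J,\qquad y\mapsto(p_j,[\alpha_j])_{j\in J}.
$$
Let $W$ be the closure of its image, and let $j_0$ be the least element of $J$. Let $q$ be the projection of $W$ which forgets the factor $j_0$, and let $p:W\to\PP^n$ be the coordinate $p_{j_0}$. At a general point $w\in W$ the fiber of $q$ is smooth. We call the irreducible component of this fiber through $w$ the \textit{leaf} through $w$. All these objects depend on $B$ alone, and not on $R$.

\begin{thm}\label{thm_foliation}
Let $x=(f,t_i,g_i)$ be a general point of $R$. Then $p$ maps the leaf through $\gamma(\pi(x))$ onto the curve $f(\PP^1)$.
\end{thm}

\begin{proof}
By Construction~\ref{constr}, the map
$$
h:\KK\times\CC^J\dashrightarrow W,\qquad(f,\psi,t_j)\mapsto([f(t_j)],[\psi(t_j)])_{j\in J}
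$$
is dominant, and it takes the data of $x$ to $\gamma(\pi(x))$. Its differential is surjective at a general point. So a vector tangent to a leaf at a general point of $W$ lifts to a deformation of $(f,\psi,t_j)$ which fixes the $d+e+1$ flags with $j\ne j_0$. By Proposition~\ref{prop_rigid}, its image under $dp$ is tangent to $f(\PP^1)$.

Thus $p$ has rank at most one on a dense open subset of a general leaf, and the image of the leaf is irreducible of dimension at most one. This image contains $f(\PP^1)$, as one sees by varying $t_{j_0}$ and fixing the other data.
\end{proof}

\begin{cor}\label{cor_unique}
Let $R'$ be a divisor as in Situation~\ref{sit} with $\pi(R')=B$, possibly equal to $R$. If $y\in B$ is general, and $x\in R$ and $x'\in R'$ lie over $y$, then $x=x'$.
\end{cor}

\begin{proof}
Both divisors are generically finite over $B$, so $x$ and $x'$ are general points of them. By Theorem~\ref{thm_foliation} the two maps have the same image $C$, and by Lemma~\ref{lem_general}(iv) both are the normalization of $C$. The marked points map to smooth points of $C$. For $j\in J$ the point $p_j$ is determined by $\gamma(y)$. For $i\notin J$ the point $p_i$ is the only point of $C\cap g_iZ_i$, by \eqref{eq_once}.
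\end{proof}

\section{The Geometric Construction}\label{sec_geometry}

Let $R\subset I$ be the preimage of a boundary divisor of $\Mb$. Our goal is to show that $R$ is not branching.

A general point of $R$ has two components, of degrees $d_1$ and $d_2$, carrying complementary sets $S_1$ and $S_2$ of marked points. We number them so that $d_2>0$. Choose coordinates $x$ and $y$ on the components which vanish at the node and are finite at the marked points $x_j$ and $y_j$. The map is then given by $V$-valued polynomials $f_1(x)$ and $f_2(y)$ of degrees $d_1$ and $d_2$, with $f_1(0)=f_2(0)=\hat p$. Put $v_k=f_k'(0)$. If $d_k>0$, then $v_k\notin\CC\hat p$.

Let $A=(\hat p_i\otimes\alpha_i)_i$ be a covector, with $\alpha_i$ vanishing on $T_i$. By Lemma~\ref{lem_covector}, it vanishes on $d\pi(TR)$ if and only if the following two conditions hold. First, each $\alpha_i$ vanishes on the derivative of the map at the $i$th marked point. Second, there is an $\alpha_0\in V^*$ such that
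$$
\Psi_1=\frac{\alpha_0}{x}+\sum_{j\in S_1}\frac{\alpha_j}{x-x_j}
\qquad\text{and}\qquad
\Psi_2=-\frac{\alpha_0}{y}+\sum_{j\in S_2}\frac{\alpha_j}{y-y_j}
$$
vanish at infinity to orders at least $d_1+2$ and $d_2+2$. The first condition comes from moving the marked points, and the second from varying the coefficients of $f_1$ and $f_2$.

Assume these conditions. The functions $\Psi_k\cdot f_k$ and $\Psi_k\cdot f_k'$ have at most one pole, which is simple, and they vanish at least twice at infinity. So they are zero. Let $\beta_k$ be the constant term of the Laurent series of $\Psi_k$ at $0$. Expanding at $0$, we obtain
\begin{equation}\label{eq_node}
\alpha_0\cdot\hat p=0,\qquad\alpha_0\cdot v_k=0,\qquad\beta_k\cdot\hat p=0.
\end{equation}

The map is smoothed by $f_1(x)+f_2(y)-\hat p$ on the curves $xy=\tau$. To first order in $\tau$, this moves $f_1(x_j)$ by $v_2/x_j$ and $f_2(y_j)$ by $v_1/y_j$. Since $\beta_1=-\sum_{S_1}\alpha_j/x_j$, and similarly for $\beta_2$, a critical covector must satisfy
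\begin{equation}\label{eq_smoothing}
\beta_1\cdot v_2+\beta_2\cdot v_1=0.
\end{equation}

\begin{prop}\label{prop_boundary}
The divisor $R$ is not branching.
\end{prop}

\begin{proof}
Suppose that it is. Near a general point of $R$ we have $d\pi(TI)=d\pi(TR)$ along $R$, by \eqref{eq_local}. So \eqref{eq_smoothing} holds for every covector vanishing on $d\pi(TR)$, at every nearby point of $R$. Start with a nonzero such covector $A$.

We may apply an element $h\in GL(V)$ to one component, together with the translates $g_jZ_j$ and the forms $\alpha_j$ belonging to it. (To act on $g_j$, rescale $h$ into $SL(V)$.) Do this to the second component, with $h$ near the identity and fixing $\hat p$ and $\alpha_0$. The two conditions above are preserved, and so
$$
\beta_1\cdot hv_2+\beta_2\cdot h^{-1}v_1=0.
$$
By \eqref{eq_node}, this depends only on the automorphism which $h$ induces on $\ker\alpha_0/\CC\hat p$. That automorphism is arbitrary near the identity. Multiplying it by scalars shows that the two terms vanish separately. We conclude that
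\begin{equation}\label{eq_beta}
\beta_1\in\CC\alpha_0,\qquad\text{and}\qquad\beta_2\in\CC\alpha_0\ \text{ if }d_1>0.
\end{equation}
This too holds at all nearby points of $R$. There are three cases.

\smallskip
Case 1: $d_1>0$ and $\alpha_0=0$. Slide the node along the first component to a small value $x=z$, keeping $\Psi_1$. Then glue again, after applying to this component an element of $GL(V)$ near the identity which takes $f_1(z)$ to $\hat p$. At the new point, \eqref{eq_beta} says that $\Psi_1(z)=0$. Hence $\Psi_1=0$, and in the same way $\Psi_2=0$. This contradicts $A\ne 0$.

\smallskip
Case 2: $d_1>0$ and $\alpha_0\ne 0$. Put $\varphi=x\Psi_1$, so that $\varphi(0)=\alpha_0$. Slide the node to $x=z$ and replace $\Psi_1$ by $\varphi/(x-z)$. This rescales the residues at the $x_j$ and preserves the order at infinity. At the new node the residue is $\varphi(z)$ and the constant term is $\varphi'(z)$. The group $GL(V)$ acts transitively on pairs consisting of a nonzero vector and a nonzero form vanishing on it. So we can glue again after taking $(f_1(z),\varphi(z))$ to $(\hat p,\alpha_0)$.

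Now \eqref{eq_beta} says that $\varphi'(z)\in\CC\varphi(z)$ for all small $z$. Thus $\Psi_1$ takes its values in $\CC\alpha_0$, and in the same way so does $\Psi_2$. Each $\Psi_k$ is nonzero, so it has at least $d_k+2$ poles, of which at least $d_k+1$ are marked points. Therefore $\alpha_0$ vanishes on the whole curve, and on $T_j$ for all $j$ in a set $J$ of $d+2$ indices.

At a general point of $R$ the curve spans a linear space of dimension $\min(d,n)$, and the $T_j$ are general subspaces containing the $\hat p_j$. It follows that $d+\sum_Jk_j<n$. But then, at every point of $I$ with smooth domain, some hyperplane contains the curve and these $T_j$. By Lemma~\ref{lem_relation} with $e=0$, the differential $d\pi$ is invertible at no such point. This contradicts $N>0$.

\smallskip
Case 3: $d_1=0$. If $|S_1|\ge 3$, the contracted component has moduli and $\pi(R)$ is not a divisor. So we may assume that $S_1=\{1,2\}$. Both $\alpha_1+\alpha_2$ and $\alpha_1/x_1+\alpha_2/x_2$ lie in $\CC\alpha_0$, and hence so do $\alpha_1$ and $\alpha_2$. It follows that $\Psi_2\ne 0$, and that $\alpha_0$ vanishes on $T_1$ or on $T_2$, say on $T_1$.

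Discard the contracted component and put the first marked point at $y=0$. Choose the second marked point and $g_2$ generally. The result is a general point of $I$, and the residues of $\Psi_2$ give a nonzero critical covector there. This again contradicts $N>0$.
\end{proof}

\begin{thm}\label{thm_main}
In Setup~\ref{setup} we have $\GG=S_N$.
\end{thm}

\begin{proof}
By Proposition~\ref{prop_boundary}, every branching divisor is as in Situation~\ref{sit}. Corollaries~\ref{cor_index} and~\ref{cor_unique} verify the assumptions of Lemma~\ref{lem_monodromy}.
\end{proof}

\section{Application: Gromov--Witten and Schubert Problems}\label{sec_application}

\begin{cor}\label{cor_GW}
Let $n\ge 2$ and $d\ge 1$, and let $2\le c_i\le n$ be integers with $\sum(c_i-1)=(n+1)d+n-3$. Consider the $N$ rational curves of degree $d$ in $\PP^n$ which meet general linear spaces of codimensions $c_1,\ldots,c_m$. Their monodromy group over the product of the Grassmannians is $S_N$.
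\end{cor}

\begin{proof}
The variety $Y$ dominates the product of the Grassmannians, and pulling back a cover can only decrease its monodromy group. Now apply Theorem~\ref{thm_main}.
\end{proof}

For example, the group is $S_{92}$ for the conics meeting eight lines in $\PP^3$, and $S_{80160}$ for the twisted cubics meeting twelve lines. It is $S_{105}$ for the rational quintics through ten points of $\PP^3$.

The monodromy group is the Galois group of the corresponding extension of function fields \cite{Harris}. So the curves in Corollary~\ref{cor_GW} can be found from the linear spaces by radicals if and only if $N\le 4$. By Hilbert's irreducibility theorem, for linear spaces defined over $\QQ$ and outside a thin set, the absolute Galois group of $\QQ$ acts on the curves through all of $S_N$.

In degree one we obtain the sharp form of Theorem~\ref{thm_BMS}.

\begin{cor}
The Galois group of every Schubert problem of lines in projective space is the full symmetric group.
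\end{cor}

\begin{proof}
Each Schubert condition asks a line to lie in a linear space $F_i$ and to meet a linear space $E_i\subset F_i$. Fix general $F_i$ and let $P$ be their intersection. As the $E_i$ vary, the $E_i\cap P$ are general linear subspaces of $P$. Those of codimension at most one impose no condition. The others define a problem as in Corollary~\ref{cor_GW} with the same solutions, and its group is a subgroup of the original one.
\end{proof}

\begin{rmk}\label{rmk_B}
Consider the conics in $\PP^3$ which pass through three points and meet two smooth curves of degrees $\delta_1,\delta_2\ge 2$. Hypothesis A holds, but the three points and either curve violate Hypothesis B. Each conic lies in the plane of the three points, and is determined by choosing one point of each curve in that plane. So $N=\delta_1\delta_2$, and $\GG$ is contained in the proper subgroup $S_{\delta_1}\times S_{\delta_2}$ of $S_N$.
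\end{rmk}

\begin{thebibliography}{BMS15}

\bibitem[BMS15]{BMS} C.~J. Brooks, A. Mart\'in del Campo, and F. Sottile, \emph{Galois groups of Schubert problems of lines are at least alternating}, Trans. Amer. Math. Soc. \textbf{367} (2015), 4183--4206.

\bibitem[CC06]{CC} L. Chiantini and C. Ciliberto, \emph{On the concept of $k$-secant order of a variety}, J. London Math. Soc. (2) \textbf{73} (2006), 436--454.

\bibitem[CR18]{CR} I. Coskun and E. Riedl, \emph{Normal bundles of rational curves in projective space}, Math. Z. \textbf{288} (2018), 803--827.

\bibitem[EH83]{EH} D. Eisenbud and J. Harris, \emph{Divisors on general curves and cuspidal rational curves}, Invent. Math. \textbf{74} (1983), 371--418.

\bibitem[FP97]{FP} W. Fulton and R. Pandharipande, \emph{Notes on stable maps and quantum cohomology}, Algebraic geometry, Santa Cruz 1995, Proc. Sympos. Pure Math. \textbf{62}, Part 2, Amer. Math. Soc., 1997, 45--96.

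\bibitem[Har79]{Harris} J. Harris, \emph{Galois groups of enumerative problems}, Duke Math. J. \textbf{46} (1979), 685--724.

\bibitem[Ran07]{Ran} Z. Ran, \emph{Normal bundles of rational curves in projective spaces}, Asian J. Math. \textbf{11} (2007), 567--608.

\bibitem[Sac80]{Sacchiero} G. Sacchiero, \emph{Fibrati normali di curve razionali dello spazio proiettivo}, Ann. Univ. Ferrara Sez. VII \textbf{26} (1980), 33--40.

\bibitem[SW15]{SW} F. Sottile and J. White, \emph{Double transitivity of Galois groups in Schubert calculus of Grassmannians}, Algebr. Geom. \textbf{2} (2015), 422--445.

\bibitem[SY21]{SY} F. Sottile and T. Yahl, \emph{Galois groups in enumerative geometry and applications}, arXiv:2108.07905.

\bibitem[Vak06]{Vakil} R. Vakil, \emph{Schubert induction}, Ann. of Math. (2) \textbf{164} (2006), 489--512.

\bibitem[Wel05]{Wel} J.-Y. Welschinger, \emph{Spinor states of real rational curves in real algebraic convex $3$-manifolds and enumerative invariants}, Duke Math. J. \textbf{127} (2005), 89--121.

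\end{thebibliography}

\end{document}
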